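# Stability conditions from stable polynomials: a proof of Li's conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chunyi Li proposed a version of the Bayer–Macrì–Toda conjecture in every dimension. It predicts that interlacing real polynomials define Bridgeland stability conditions on projective spaces and abelian varieties, and on every polarized variety once the roots are sufficiently separated. We prove all three predictions. We also determine a full component of the stability manifold of a very general abelian variety of any dimension. The method has a parallel in the domination argument in Chern's study of the six-sphere.

## 1. Introduction

### 1.1 The problem

Let $(X,H)$ be a smooth connected polarized complex projective variety of dimension $n\ge1$. Let $\operatorname{Stab}(X)$ be the space of stability conditions on $D^b(X)$ with the support property for the full numerical Grothendieck group. Let $\operatorname{Stab}_H(X)$ be the analogous space for the lattice $\Lambda_H$ of vectors $\lambda_H(E)=(H^{n-j}\mathrm{ch}_jE)_{0\le j\le n}$.

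For a complex polynomial $g$ of degree at most $n$, put
$$\hat g(H)=\sum_{j=0}^n g^{(j)}(0)H^{n-j},\qquad Z_g(E)=\int_X\hat g(H)\,\mathrm{ch}(E).$$
Thus $Z_g$ takes the value $g(t)$ on $\mathbf v(t)=(1,t,\dots,t^n/n!)$. For $g=(x-z)^n$ it is the usual charge $n!\int e^{-zH}\mathrm{ch}$.

Let $\mathfrak h$ be the open upper half-plane. Let $\mathcal H_n(a)$ be the set of monic polynomials of degree $n$ whose roots have imaginary part $>a$, and put $\mathcal H_n=\mathcal H_n(0)$. The *pencil* of $g$ consists of the real polynomials $cg+\bar c\bar g$, $c\in\mathbb C^*$. For $g\in\mathcal H_n$ these have simple real roots (Lemma 7.1). Let $\mathcal U_n(d)\subset\mathcal H_n$ be the set where any two roots of any member of the pencil are at distance $>d$. In particular $\mathcal U_n(0)=\mathcal H_n$.

**The $\mathrm{Stab}^d$ conjecture** (Li [Li1, Conjectures 1.1 and 8.1]). *There is a continuous family $\sigma_g\in\operatorname{Stab}_H(X)$, $g\in\mathcal U_n(d)$, with central charge $Z_g$ and with $\sigma_g\otimes\mathcal O(H)=\sigma_{g(x-1)}$.*

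Li describes the charges by the interlacing of their real and imaginary parts. By the Hermite–Biehler theorem they are the $cZ_g$ with $c\ne0$ and $0\le\arg c<\pi$. The factor $c$ is absorbed by the usual $\mathbb C$-action. Li predicts that the conjecture holds for every $(X,H)$ when $d\gg0$, and with $d=0$ for $\mathbb P^n$ and abelian varieties. One cannot take $d=0$ in general [Li1, Remark 1.4].

### 1.2 Previous results

- The case $d=0$ was known for curves, surfaces, and threefolds satisfying the Bayer–Macrì–Toda inequality [BMT, BMS, Li1]. These include $\mathbb P^3$ [Mac] and abelian threefolds [MP, BMS].
- Building on [Liu, LMPSZ], Li [Li2] proved that stability conditions exist on every $X$. This construction and its extension [L+] give the family $g=(x-z)^n$ on $\mathbb P^n$. On $X\subset\mathbb P^N$ they give large-volume charges twisted by $\mathrm{td}(X)/\mathrm{td}(\mathbb P^N)$. Cheng [Che] proved their full support property.
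- Li, Liu, Perry and Zhao [LLPZ] proved a corrected Bayer–Macrì–Toda inequality for $\mathrm{ch}_3$ on every $X$; see also [CF]. The manuscript [OAI] treats the exact large-volume charges on threefolds with trivial canonical bundle.
- For abelian threefolds, $\operatorname{Stab}_H$ was determined in [BMS, FLZ]. A full component of $\operatorname{Stab}(E^3)$, for $E$ an elliptic curve without complex multiplication, was determined in [HS].

To my knowledge, the conjecture was not known for any variety of dimension $n\ge4$, for any $d$.

### 1.3 New results

**Theorem A.** *For every $(X,H)$ the $\mathrm{Stab}^d$ conjecture holds for some $d$. It holds with $d=0$ for $(\mathbb P^n,\mathcal O(1))$ and for every polarized abelian variety. In all cases the $\sigma_g$ have the full support property.*

**Theorem B.** *Let $X$ be an abelian variety. Then $(\lambda,g)\mapsto\lambda\cdot\sigma_g$ is a homeomorphism from $\mathbb C\times\mathcal H_n$ onto a connected component of $\operatorname{Stab}_H(X)$. This component is contractible. For very general $(X,H)$ it is a component of $\operatorname{Stab}(X)$.*

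**Theorem C.** *Let $(X,H)$ be arbitrary. Let $\gamma$ be a unit in the ring $N$ of cycles with complex coefficients modulo numerical equivalence, for instance $1$ or $\sqrt{\mathrm{td}X}$. For some $a>0$ there is a continuous family $\sigma_g\in\operatorname{Stab}(X)$, $g\in\mathcal H_n(a)$, with charge $\int\hat g(H)\,\gamma\,\mathrm{ch}$ and with $\sigma_g\otimes\mathcal O(H)=\sigma_{g(x-1)}$.*

By [Li1, Theorem 1.3(5)], Theorem A gives Bogomolov–Gieseker inequalities involving all Chern characters on $\mathbb P^n$ and on abelian varieties. Namely, a $\sigma_g$-stable object $E$ satisfies
$$\lambda_H(E)=\pm\sum_{i=1}^n(-1)^ia_i\mathbf v(t_i),\qquad a_i\ge0.$$
Here $t_1<\dots<t_n\le\infty$ are the roots of the member $B$ of the pencil with $Z_B(E)=0$, and $\mathbf v(\infty)=(0,\dots,0,1)$.

### 1.4 The method

Chern's argument, as explained by Bryant [Bry], compares a complex structure with a reference structure through $\theta=r\eta+s\bar\eta$. The vanishing of the $(3,0)$-part of a real form forces $\det r=\det\bar s$. Positivity makes one of $r,s$ strictly dominate the other, so that vanishing is impossible.

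A similar opposition between vanishing and domination holds for central charges. If $|Q|<|P|$ on semistable objects, then $P+\zeta Q$ cannot vanish on them for $|\zeta|\le1$. Our main tool, Theorem 3.2, is a converse: *if the charges $P+\zeta Q$, $|\zeta|<1$, belong to a continuous family of stability conditions, then $P$ dominates $Q$ on all their semistable objects.*

So existence in dimension $n-1$ yields sharp inequalities, and those inequalities yield existence in dimension $n$. A comparison of determinants like Chern's appears in Section 7.

## 2. Preliminaries

Fix a triangulated category and a class map $v$ to a finite-rank lattice $\Lambda$. For a stability condition $\sigma=(Z,\mathcal P)$, write $\phi^\pm_\sigma(E)$ for the extreme Harder–Narasimhan (HN) phases and $m_\sigma(E)$ for the mass. The topology is given by Bridgeland's metric [Bri]
$$\operatorname{dist}(\sigma,\sigma')=\sup_{E\ne0}\max\Big\{|\phi_\sigma^\pm(E)-\phi_{\sigma'}^\pm(E)|,\ \Big|\log\frac{m_\sigma(E)}{m_{\sigma'}(E)}\Big|\Big\}.$$
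For $\lambda\in\mathbb C$, the condition $\lambda\cdot\sigma$ has charge $e^\lambda Z$ and phases increased by $\operatorname{Im}\lambda/\pi$. The condition $\sigma\otimes L$ has slicing $\mathcal P\otimes L$. By taking orthogonals, an inequality $\phi^-_{\sigma'}\ge\phi^-_\sigma+c$ for all objects is equivalent to the same inequality for $\phi^+$.

For $W\in\operatorname{Hom}(\Lambda,\mathbb C)$ put
$$\|W\|_\sigma=\sup\frac{|W(E)|}{|Z(E)|},\qquad K(\sigma)=\sup\frac{\|v(E)\|}{|Z(E)|},$$
with suprema over $\sigma$-semistable objects. The support property says that $K(\sigma)<\infty$. For every object $E$ we have $|W(E)|\le\|W\|_\sigma m_\sigma(E)$. Hence
$$\|W\|_{\sigma'}\le e^{\operatorname{dist}(\sigma,\sigma')}\|W\|_\sigma,\tag{2.1}$$
and likewise for $K$.

We use the following known facts.

**(F1)** [Bay, Theorem 1.2; BMS, Proposition A.5]. The map $\sigma\mapsto Z$ is a local homeomorphism. Let $q$ be a quadratic form on $\Lambda_{\mathbb R}$ that is nonnegative on $\sigma$-semistable objects. Let $Z_t$ be a path starting at $Z$, with $q$ negative definite on every $\ker Z_t$. Then the path lifts to a path $\sigma_t$ starting at $\sigma$, and $q\ge0$ on all $\sigma_t$-semistable objects.

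**(F2)** As for any local homeomorphism of Hausdorff spaces, two continuous lifts of a map from a connected space agree if they agree at one point. If every path in a continuous family lifts, with continuously varying initial points, then the lifts form a continuous family.

**(F3)** [Ike]. For a triangle $A\to E\to B$ one has $m_\sigma(E)\le m_\sigma(A)+m_\sigma(B)$.

**(F4)** [Pol, §2; Li2, Proposition 3.4]. Let $f:Y\to X$ be a finite surjection of smooth projective varieties. Suppose $\sigma$ on $Y$ satisfies $f^*f_*\mathcal P(\phi)\subset\mathcal P(\le\phi)$ for all $\phi$. Then $Z\circ f^*$ and the categories $\{E:f^*E\in\mathcal P(\phi)\}$ define a stability condition $f_\sharp\sigma$ on $X$.

**(F5)** [Pol, Corollary 2.2.2]. Let $\iota:X\hookrightarrow Y$ be an embedding of smooth projective varieties. Suppose $\sigma$ on $Y$ satisfies $\mathcal O_X\otimes\mathcal P(\phi)\subset\mathcal P(\ge\phi)$ for all $\phi$. Then $Z\circ\iota_*$ and the categories $\{E:\iota_*E\in\mathcal P(\phi)\}$ define a stability condition $\iota^\sharp\sigma$ on $X$.

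In (F4) and (F5), support holds for the induced lattice. The functors preserve HN filtrations, so neither operation increases $\operatorname{dist}$.

The next lemma is a standard variant of [Bri, Lemma 6.4].

**Lemma 2.1.** *If $\sigma,\sigma'$ have the same charge and $|\phi^\pm_\sigma-\phi^\pm_{\sigma'}|\le1$ on all objects, then $\sigma=\sigma'$.*

*Proof.* Let $E\in\mathcal P(\phi)$. Take a triangle $A\to E\to B$ with $A\in\mathcal P'(>\phi)$ and $B\in\mathcal P'(\le\phi)$. Then $A\in\mathcal P'((\phi,\phi+1])$. Also $A\in\mathcal P(>\phi-1)$ and $B[-1]\in\mathcal P(\le\phi)$, so $A\in\mathcal P((\phi-1,\phi])$. If $A\ne0$, then $Z(A)$ lies in two disjoint half-open half-planes. Hence $E\in\mathcal P'(\le\phi)$. Dually $E\in\mathcal P'(\ge\phi)$. ∎

**Lemma 2.2.** *Let $\sigma_t$ be a continuous path whose charges $Z_t$ are $C^1$ in $t$. For $\sigma_t$-semistable $E$ put $w_t(E)=\dot Z_t(E)/Z_t(E)$. Let $c(t)$ be continuous.*

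1. *If always $\operatorname{Im}w_t\ge\pi c(t)$, then $\phi_t^\pm(E)-\int_0^tc$ is nondecreasing for every $E\neq0$.*
2. *If always $\operatorname{Re}w_t\ge c(t)$, then $\log m_t(E)-\int_0^tc$ is nondecreasing for every $E\neq0$.*

*The same holds with the inequalities reversed. In particular $\operatorname{dist}(\sigma_0,\sigma_1)\le\int_0^1\|\dot Z_t\|_{\sigma_t}dt$.*

*Proof.* (1) By the $\mathbb C$-action we may take $c=0$. It suffices to show that $\phi^-_{t+h}(E)\ge\phi^-_t(E)-o(h)$ as $h\downarrow0$. We may assume $E\in\mathcal P_t(\phi)$.

Let $A\to E\to B$ be the triangle in which $B$ is the last $\sigma_{t+h}$-HN factor, of phase $\psi$. The $\sigma_t$-phases of $A$ and $B$ are close to $\phi$. The triangle $E\to B\to A[1]$ therefore gives $\phi_t^-(B)\ge\phi$, so $\arg Z_t(B)\ge\pi\phi$. Since $K$ is locally bounded,
$$Z_t(B)=Z_{t+h}(B)\big(1-hw_{t+h}(B)+o(h)\big)$$
uniformly in $B$. Thus $\arg Z_t(B)\le\pi\psi+o(h)$, as required. Reversing the path gives the opposite statement.

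(2) By (1), phases are locally Lipschitz in $t$. Let $E_j$ be the $\sigma_t$-HN factors of $E$. For small $|h|$, the $\sigma_{t+h}$-phases of the $E_j$ lie in disjoint intervals of length $O(h)$. Hence $m_{t+h}(E)=\sum_j|Z_{t+h}(E_j)|+O(h^2)$. So $m_t(E)$ has derivative $\sum_j|Z_t(E_j)|\operatorname{Re}w_t(E_j)$, and the claim follows. ∎

## 3. The domination theorem

Fix $P,Q\in\operatorname{Hom}(\Lambda,\mathbb C)$ and put $Z_\zeta=P+\zeta Q$. A *disc* means an open round disc or an open half-plane in $\mathbb C$. Call a disc $\Delta$ *free for $\sigma$* if $Z_\zeta(E)\ne0$ for every $\zeta\in\Delta$ and every $\sigma$-semistable $E$. For the unit disc, this means that $P(E)\ne0$ and $|Q(E)|\le|P(E)|$.

In the next two proofs we may assume that $\Delta$ is the unit disc, because a half-plane is an increasing union of round discs.

**Lemma 3.1.** *Let $\sigma$ have charge $Z_{\zeta_0}$ with $\zeta_0\in\Delta$, and let $\Delta$ be free for $\sigma$. Then $\sigma$ extends to a continuous family $\sigma_\zeta$, $\zeta\in\Delta$, with charges $Z_\zeta$. The disc $\Delta$ is free for every $\sigma_\zeta$.*

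*Proof.* Let $|\zeta_0|<r<1$. On $\sigma$-semistable objects,
$$|P|^2-r^2|Q|^2\ge(1-r^2)|P|^2\ge\tfrac14(1-r^2)|Z_{\zeta_0}|^2.$$
So $q=|P|^2-r^2|Q|^2-\epsilon\|v\|^2$ is nonnegative on them for small $\epsilon>0$. It is negative definite on $\ker Z_\zeta$ for $|\zeta|\le r$. By (F1) and (F2), the family lifts over $|\zeta|\le r$, and $r|Q|\le|P|$ on all its semistable objects. Let $r\to1$. ∎

**Theorem 3.2 (Domination).** *Let $\sigma_\zeta$ be a continuous family with charges $Z_\zeta$, parametrized by a disc $\Delta$. Then $\Delta$ is free for every $\sigma_\zeta$.*

*Proof.* Call a round disc $\Delta'\subset\Delta$ *good* if it is free for $\sigma_\zeta$ for one $\zeta\in\Delta'$. By Lemma 3.1 and (F2), it is then free for all such $\sigma_\zeta$. By the support property, every point is the centre of a good disc.

Let $\Delta_0=\{|\zeta|<r\}$ be the largest good disc centred at $0$, and suppose $r<1$. Then some point $p$ with $|p|=r$ lies in the closure of
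$$S=\{\zeta: Z_\zeta(E)=0\text{ for some $\sigma_0$-semistable }E\}.$$
Choose a good disc $\Delta_1=\{|\zeta-p|<\rho\}$. For $0<t<1$ consider the round disc
$$\Delta_t=\big\{(1-t)(|\zeta|^2-r^2)+t(|\zeta-p|^2-\rho^2)<0\big\}.$$
It satisfies $\Delta_0\cap\Delta_1\subset\Delta_t\subset\Delta_0\cup\Delta_1$. Pick $\zeta\in\Delta_0\cap\Delta_1$. Both $\Delta_0$ and $\Delta_1$ are free for $\sigma_\zeta$, so $\Delta_t$ is good.

For small $t$ we have $0\in\Delta_t$, and hence $\Delta_t\cap S=\emptyset$. But $\Delta_t$ is an open set containing $p$. This is a contradiction. ∎

We record four consequences.

**Corollary 3.3.** *Lifting segments from $\sigma=(Z,\mathcal P)$ defines a continuous section $s_\sigma$ on the ball $\|W-Z\|_\sigma<1$. On the ball $\|W-Z\|_\sigma\le\frac14$ it is $\frac43$-Lipschitz from $\|\cdot\|_\sigma$ to $\operatorname{dist}$.*

*Proof.* Existence follows from Lemma 3.1 and (F2). Along the segment from $Z$ to $W$, put $D(t)=\operatorname{dist}(\sigma,\sigma_t)$. Lemma 2.2 and (2.1) give $D(t)\le\frac14\int_0^te^{D}$, whence $e^{D}\le\frac43$. Now apply Lemma 2.2 and (2.1) to any segment in the smaller ball. ∎

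**Corollary 3.4.** *Suppose the ratios $W(E)/Z(E)$, for $E$ $\sigma$-semistable, lie in the convex hull of $1$ and a compact subset of $\mathfrak h$. Then the segment from $Z$ to $W$ lifts, and all $\phi^\pm(E)$ are nondecreasing along it. With $-\mathfrak h$ in place of $\mathfrak h$, it lifts and they are nonincreasing.*

*Proof.* The ratios $\rho$ satisfy $|1-\rho|^2\le C\operatorname{Im}\rho$ for some $C$. The charge $Z+\zeta(W-Z)$ can vanish on $E$ only at $\zeta=1/(1-\rho)$. So the half-plane $\operatorname{Im}\zeta<1/C$ is free, and Lemma 3.1 applies. For real $t$, each $w_t(E)$ is $0$ or $1/(t-z)$ with $\operatorname{Im}z>0$. Apply Lemma 2.2. The other case is symmetric. ∎

**Corollary 3.5.** *If $\sigma_\zeta$ is a continuous family with charges $Z_\zeta$ for $|\zeta|\le1$, then $K(\sigma_{r\zeta})\le2K(\sigma_\zeta)$ for $|\zeta|=1$ and $0\le r\le1$.*

*Proof.* Rotate so that $\zeta=1$. By Theorem 3.2, for $0\le t<1$ each $w_t(E)$ is $0$ or $1/(t-z)$ with $|z|\ge1$. Thus $\operatorname{Re}w_t\le1/(1+t)$, and $m_1\le2m_r$ by Lemma 2.2. For $\sigma_r$-semistable $E$ we get $\|v(E)\|\le K(\sigma_1)m_1(E)\le2K(\sigma_1)|Z_r(E)|$. ∎

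If $g\in\mathcal H_n(a)$, then $\operatorname{Im}(g'/g)>0$ on $\operatorname{Im}x\le a$. Therefore
$$g+\zeta g'\in\mathcal H_n(a)\qquad\text{whenever }\operatorname{Im}\zeta\le0.\tag{3.1}$$

**Corollary 3.6.** *Let $\sigma_g$, $g\in\mathcal H_n(a)$, be a continuous family whose charge $W_g$ depends complex-linearly on $g$. Along $t\mapsto\sigma_{g(x+t)}$ all $\phi^\pm(E)$ are nondecreasing. If $g\in\mathcal H_n(a+b)$ with $b>0$, this path is $n/b$-Lipschitz.*

*Proof.* Any $\zeta$ with $\operatorname{Im}\zeta<0$ lies, together with $0$, in a closed round disc contained in $\operatorname{Im}\zeta\le0$. By (3.1), we can enlarge this disc slightly and apply Theorem 3.2. We get $W_g(E)+\zeta W_{g'}(E)\ne0$ for $\sigma_g$-semistable $E$. Hence $\operatorname{Im}(W_{g'}(E)/W_g(E))\ge0$.

If $g\in\mathcal H_n(a+b)$, then $|g'/g|\le n/b$ on $\operatorname{Im}x\le a$. So $g+\zeta g'\in\mathcal H_n(a)$ for $|\zeta|<b/n$, and Theorem 3.2 gives $\|W_{g'}\|_{\sigma_g}\le n/b$. Both claims now follow from Lemma 2.2. ∎

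## 4. Powers of the projective line

Let $Y_n=(\mathbb P^1)^n$. We identify a charge on $Y_n$ with the polynomial $F$, of degree at most one in each variable, whose value at $k\in\mathbb Z^n$ is the charge of $\mathcal O(k)$.

Put $\mathbb L=\{\operatorname{Im}x\le0\}\cup\{\infty\}$. Let $\mathcal S_n$ consist of those $F$ in which $x_1\cdots x_n$ has coefficient $1$ and whose multihomogenization has no zero on $\mathbb L^n$.

The set $\mathcal S_n$ is open in an affine space. It is also connected. Indeed, a Möbius transformation identifies $\mathbb C^*\mathcal S_n$ with the multi-affine polynomials having no zero on the closed unit polydisc, and $F(z)\mapsto F(rz)$ contracts these to constants.

**Theorem 4.1.** *There is a continuous family $\sigma_F\in\operatorname{Stab}(Y_n)$, $F\in\mathcal S_n$, with charge $F$, such that:*

1. *it is equivariant under permutations of the factors;*
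2. *$\sigma_F\otimes\mathcal O(e_i)=\sigma_{F(x-e_i)}$;*
3. *$\phi^\pm_{\sigma_F}(E\otimes\mathcal O(-e_i))\le\phi^\pm_{\sigma_F}(E)$ for all $E\ne0$.*

We begin with a simple case of gluing, in the sense of [CP]. Let $p:Y\times\mathbb P^1\to Y$ be the projection, where $Y=Y_{n-1}$. For $G\in D^b(Y\times\mathbb P^1)$ put $G_k=Rp_*(G\otimes\mathcal O_{\mathbb P^1}(-k))$. There are triangles
$$G_1\boxtimes\mathcal O(-1)\to G_0\boxtimes\mathcal O\to G,\qquad G_{k+1}\to G_k^{\oplus2}\to G_{k-1}.\tag{4.1}$$

**Lemma 4.2.** *Let $\sigma=(Z,\mathcal P)\in\operatorname{Stab}(Y)$. Then*
$$\hat Z(G)=Z(G_0)+Z(G_1),\qquad\hat{\mathcal P}(\phi)=\{G:G_0,G_1\in\mathcal P(\phi)\}$$
*define $\hat\sigma\in\operatorname{Stab}(Y\times\mathbb P^1)$, depending continuously on $\sigma$.*

*Proof.* Let $G\in\hat{\mathcal P}(\phi)$ and $G'\in\hat{\mathcal P}(\phi')$ with $\phi>\phi'$. By (4.1), $G'_{-1}$ has phases at most $\phi'+1$. So $\operatorname{Hom}(G_0,G'_0)=\operatorname{Hom}(G_1[1],G'_{-1})=0$. Adjunction and (4.1) give $\operatorname{Hom}(G,G')=0$.

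For arbitrary $G\ne0$, let $\phi$ be the largest phase occurring in $G_0\oplus G_1$. Let $A_i\to G_i\to B_i$ split off the HN factor of phase $\phi$, which may be zero. Since $\operatorname{Hom}(A_1\boxtimes\mathcal O(-1),B_0\boxtimes\mathcal O)=0$, the first map of (4.1) is compatible with these triangles. The $3\times3$ lemma gives a triangle $A\to G\to B$ with components $A_i$ and $B_i$. Repeating with $B$ gives an HN filtration.

For semistable $G$ we have $|\hat Z(G)|=|Z(G_0)|+|Z(G_1)|$, which gives the support property. The phases and mass of any $G$ are those of $G_0\oplus G_1$, which gives continuity. ∎

*Proof of Theorem 4.1.* We use induction on $n$. On a point, give $\mathbb C$ charge $1$ and phase $0$.

**Construction.** Write $F=yA+B$, where $y=x_n$ and $A\in\mathcal S_{n-1}$. The coefficient of $x_1\cdots x_{n-1}$ in $F_y=F(\cdot,y)$ is $y-\tau$, for some $\tau\in\mathfrak h$. For $y\in\mathbb L$,
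$$\frac{F_y}{y-\tau}=A+\zeta(B+\tau A)\in\mathcal S_{n-1},\qquad\zeta=\frac1{y-\tau}.$$
Here $\zeta$ ranges over a closed round disc, and a slightly larger open disc still maps into $\mathcal S_{n-1}$.

Put $\rho_F=\log(-\tau)\cdot\sigma_{F_0/(-\tau)}$, using the principal logarithm. It has charge $F_0$. By Theorem 3.2 there is a compact set $\Gamma\subset\mathfrak h$ such that every $\rho_F$-semistable $E$ satisfies
$$F_y(E)=A(E)(y-\tau_E),\qquad A(E)\ne0,\quad\tau_E\in\Gamma.$$
So the ratios $-F_{-1}(E)/F_0(E)=-1-1/\tau_E$ lie in a compact subset of $\mathfrak h$.

By (4.1), $F(G)=F_0(G_0)-F_{-1}(G_1)$. The charge of $\hat\rho_F$ is $F_0(G_0)+F_0(G_1)$, and for semistable $G$ these two summands lie on the same ray. Thus Corollary 3.4 applies to the segment from this charge to $F$. Define $\sigma_F$ as the endpoint of its lift. It is continuous in $F$ by (F2).

Since $\mathcal S_n$ is connected, it suffices to check (1) and (2) at one point each.

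**Proof of (1).** Start from a point and apply $\sigma\mapsto(-\log2)\cdot\hat\sigma$ a total of $n$ times. Call the result $\sigma^{\rm alg}$. Its charge is $\prod(x_i+\frac12)$, and its phases are integers. An object $G$ is semistable of phase $0$ exactly when $R\Gamma(G(-k))$ lies in degree $0$ for all $k\in\{0,1\}^n$. So $\sigma^{\rm alg}$ is permutation invariant.

Let $F^\epsilon=\prod(x_i+\frac12-i\epsilon)$. By induction $\sigma_{F^\epsilon}\to\sigma^{\rm alg}$ as $\epsilon\downarrow0$, since the segments in the construction shrink to points. Local injectivity of $\sigma\mapsto Z$ shows that $\sigma_{F^\epsilon}$ is invariant for small $\epsilon$.

**Proof of (2).** By (1) we may take $i=n$. Take $F=A\cdot(y-\tau)$. We compare
$$\sigma=\sigma_F\qquad\text{and}\qquad\sigma'=\sigma_{A\cdot(y+1-\tau)}\otimes\mathcal O(e_n),$$
which both have charge $F$. Put $\alpha_k=\frac1\pi\arg(k-\tau)\in(-1,0)$. This is increasing in $k$. Phases on $Y$ will refer to $\sigma_A$. We claim that
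$$\phi^\pm(G_0\oplus G_1)+\alpha_0\le\phi^\pm_\sigma(G)\le\phi^\pm(G_0\oplus G_1)+\alpha_{-1}+1.\tag{4.2}$$

The lower bound is Corollary 3.4. For the upper bound, consider the charges $-\tau(A(G_0)+uA(G_1))$. At $u=1$ this is the charge of $\hat\rho_F$, and at $u_1=-1-1/\tau$ it is $F$. An open half-plane bounded by a line through $0$ and containing $1$ and $u_1$ is free for $\hat\rho_F$. It therefore carries a lift $\sigma^u$, with $\sigma^{u_1}=\sigma$.

Let $u^{-1}$ run along the segment from $1$ to $u_1^{-1}$. Then $u$ stays in that half-plane, and by Corollary 3.4 the phases of $(-\log u)\cdot\sigma^u$ are nonincreasing. Since $\arg u_1=\pi(\alpha_{-1}+1-\alpha_0)$, this proves (4.2). Likewise
$$\phi^\pm(G_1\oplus G_2)+\alpha_1\le\phi^\pm_{\sigma'}(G)\le\phi^\pm(G_1\oplus G_2)+\alpha_0+1.\tag{4.3}$$

Let $E$ be $\sigma_A$-semistable of phase $\psi$. By (4.2), the $\sigma$-phases of $E\boxtimes\mathcal O$ lie in an interval of length $<1$ with left endpoint $\psi+\alpha_0$. Its charge $-\tau A(E)$ has exactly that phase. Hence $E\boxtimes\mathcal O$ is $\sigma$-semistable of phase $\psi+\alpha_0$.

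Now let $G$ be $\sigma$-semistable of phase $\phi$. By (4.2), $G_0$ and $G_1$ have phases in $I=[\phi-\alpha_0-1,\phi-\alpha_0]$. By (4.1), $\phi^+(G_2)\le\phi-\alpha_0$. Relative duality gives
$$\operatorname{Hom}(G_2,E)=\operatorname{Hom}(G,E\boxtimes\mathcal O[1]),$$
which vanishes if $\psi<\phi-\alpha_0-1$. Thus $G_2$ also has phases in $I$. By (4.3), the $\sigma'$-phases of $G$ lie in $[\phi-1,\phi+1]$. Lemma 2.1 gives $\sigma=\sigma'$.

**Proof of (3).** For some $\epsilon>0$, the polynomial $F(x+\zeta e_i)=F+\zeta\partial_iF$ lies in $\mathcal S_n$ whenever $\operatorname{Im}\zeta<\epsilon$. This half-plane is free by Theorem 3.2. As in Corollary 3.4, phases are nondecreasing along real $\zeta$. Combine this with (2). ∎

## 5. Projective spaces

The *polarization* of $g\in\mathcal H_n$ is the symmetric multi-affine polynomial $F$ with $F(x,\dots,x)=g(x)$. The Grace–Walsh–Szegő theorem [RS] says that any value taken by such a polynomial on $D^n$, for $D$ a closed disc, is also taken on the diagonal of $D^n$. After a Möbius transformation of $\mathbb L$ to a disc, it gives $F\in\mathcal S_n$.

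We descend along $\pi:Y_n\to\operatorname{Sym}^n\mathbb P^1=\mathbb P^n$, following Li. By [Li2, Corollary 4.2], the structure sheaf of $Y_n\times_{\mathbb P^n}Y_n$ has a filtration whose factors are structure sheaves of graphs of permutations, twisted by line bundles $\mathcal O(-k)$ with $k\in\mathbb Z_{\ge0}^n$.

Since $\pi$ is flat, $\pi^*\pi_*G$ is therefore an iterated extension of objects $w^*(G\otimes\mathcal O(-k))$, with $w$ a permutation. By Theorem 4.1(1) and (3), the hypothesis of (F4) holds for $\sigma_F$. Put
$$\sigma_g=\pi_\sharp\sigma_F.$$
This depends continuously on $g$. Its charge takes the value $g(k)$ on $\mathcal O(k)$, so it is $Z_g$. Theorem 4.1(2) gives $\sigma_g\otimes\mathcal O(1)=\sigma_{g(x-1)}$. Since $\pi^*$ is injective on Grothendieck groups, full support holds. **This proves Theorem A for $\mathbb P^n$.**

The same argument applies to $Y_{n+M}\to\mathbb P^n\times\mathbb P^M$, using the product of two polarizations and the product filtration. It gives a continuous family $\sigma_{g,u}$, $(g,u)\in\mathcal H_n\times\mathcal H_M$, with charge $\int\hat g(h_1)\hat u(h_2)\,\mathrm{ch}$, equivariant under both twists. Here $h_1,h_2$ are the hyperplane classes. If $g\in\mathcal H_n(a)$ and $u\in\mathcal H_M(b)$, Corollary 3.6 gives
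$$\operatorname{dist}(\sigma_{g,u},\sigma_{g,u}\otimes\mathcal O(1,0))\le n/a,\qquad\operatorname{dist}(\sigma_{g,u},\sigma_{g,u}\otimes\mathcal O(0,1))\le M/b.\tag{5.1}$$

## 6. Arbitrary varieties: proof of Theorem C

For a fixed ample line bundle $L$, write $\delta(\sigma)=\operatorname{dist}(\sigma,\sigma\otimes L)$.

**Lemma 6.1.** *Let $V$ be a coherent sheaf on a smooth projective variety $Y$. There is a constant $C$ such that, for every stability condition with $\delta=\delta(\sigma)\le1$ and every $E$,*
$$m(E\otimes V)\le Cm(E),\qquad\phi^-(E\otimes V)\ge\phi^-(E)-C\delta.$$
*If $V$ is a quotient of $\mathcal O_Y$ and $\delta\le1/C$, then $\phi^-(E\otimes V)\ge\phi^-(E)$.*

*Proof.* Resolve $V$ by bundles $F_j$ that are sums of copies of $L^{-a_j}$, with $a_j\ge0$. In the last case take $F_0=\mathcal O_Y$. For $r\ge\dim Y$, the sheaf $V$ is a direct summand of $[F_r\to\dots\to F_0]$, because $\operatorname{Ext}^{r+1}$ between sheaves vanishes.

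The object $E\otimes F_j[j]$ has mass at most $\operatorname{rk}(F_j)e^{a_j}m(E)$. Its phases are at least $\phi^-(E)+j-a_j\delta$. The claims follow from (F3) and the closure of $\mathcal P(\ge\phi)$ under extensions and summands. ∎

Now work on $X$, and fix a norm on $N$. Identify $K_{\rm num}(X)\otimes\mathbb C$ with $N$ by $\mathrm{ch}$. For a functional $W$ and $\alpha\in N$, put $W_\alpha(v)=W(\alpha v)$. Apply Lemma 6.1 to sheaves whose classes span $N$. This gives a constant $C_0$ such that
$$\|W_\alpha\|_\sigma\le C_0|\alpha|\,\|W\|_\sigma\qquad\text{whenever }\delta(\sigma)\le1.\tag{6.1}$$
This estimate does not require full support. If $Z=\int\xi\,\mathrm{ch}$ with $\xi$ a unit, the $Z_\alpha$ exhaust all functionals on $N$. So in that case *$\delta(\sigma)\le1$ implies the full support property*. Compare [Che].

**Proposition 6.2.** *Let $\beta\in N$ be a unit. There are $\delta_0,C>0$ and a continuous map*
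$$T_\beta:\{\sigma\in\operatorname{Stab}(X):\delta(\sigma)<\delta_0\}\to\operatorname{Stab}(X)$$
*which replaces the charge $Z$ by $Z_\beta$ and satisfies $\delta(T_\beta\sigma)\le C\delta(\sigma)$.*

*Proof.* The algebra $N$ is finite-dimensional and local, so $\beta$ has a logarithm. Hence $\beta$ is a power of a unit arbitrarily close to $1$. By composition, we may assume $C_0|\beta-1|\le\frac18$. Then $\|Z_\beta-Z\|_\sigma\le\frac18$ by (6.1). Put $T_\beta\sigma=s_\sigma(Z_\beta)$. This is continuous by (F2).

Let $\delta=\delta(\sigma)\le\frac1{10}$ and $\ell=\mathrm{ch}(L^{-1})$, so that $\sigma\otimes L$ has charge $Z_\ell$. Decompose a $\sigma$-semistable object into its $(\sigma\otimes L)$-HN factors. This gives
$$\|Z_\ell-Z\|_\sigma\le\pi\delta e^\delta+e^\delta-1\le5\delta.$$
By (6.1), $\|Z_{\beta\ell}-Z_\beta\|_\sigma\le5C_0|\beta|\delta$. For small $\delta_0$ this is at most $\frac18$. Then $\sigma''=s_\sigma(Z_{\beta\ell})$ is defined, and Corollary 3.3 gives
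$$\operatorname{dist}(T_\beta\sigma,\sigma'')\le7C_0|\beta|\delta.$$

The conditions $\sigma''$ and $(T_\beta\sigma)\otimes L$ have the same charge. Comparing them through $\sigma$ and $\sigma\otimes L$, their distance is at most $\frac13+\delta+\frac13<1$. They are equal by Lemma 2.1, which proves the estimate. ∎

*Proof of Theorem C.* Choose $k$ with $L=\mathcal O(kH)$ very ample. A finite linear projection and the embedding by $|L|$ together give an embedding
$$\iota:X\hookrightarrow\mathbb P^n\times\mathbb P^M,\qquad\iota^*\mathcal O(1,0)=\iota^*\mathcal O(0,1)=L.$$
For $g\in\mathcal H_n(a)$ put $g_1(x)=k^{-n}g(kx)$. Then $g_1\in\mathcal H_n(a/k)$ and $\hat g_1(kH)=\hat g(H)$.

Fix a large $b$ and some $u\in\mathcal H_M(b)$. By (5.1) and Lemma 6.1 for $\mathcal O(1,1)$, fact (F5) applies to $\sigma_{g_1,u}$ for all large $a$. By Grothendieck–Riemann–Roch, $\iota^\sharp\sigma_{g_1,u}$ has charge
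$$\int_X\hat g(H)\,\eta\,\mathrm{ch},\qquad\eta=\hat u(kH)\,\mathrm{td}(\mathcal N_\iota)^{-1},$$
where $\mathcal N_\iota$ is the normal bundle. The unit $\eta$ is independent of $g$ and $a$.

The projection formula and (5.1) give $\delta(\iota^\sharp\sigma_{g_1,u})\le nk/a$. So for large $a$ this condition has full support, and we may define
$$\sigma_g=T_{\gamma/\eta}(\iota^\sharp\sigma_{g_1,u}).$$
This family is continuous, has the required charge, and satisfies $\delta(\sigma_g)=O(1/a)$ uniformly.

By Lemma 6.1 for $V=\mathcal O(\pm H)$, the phases for $\sigma_g\otimes\mathcal O(H)$ and $\sigma_g$ differ by $O(1/a)$. By Corollary 3.6, $\operatorname{dist}(\sigma_g,\sigma_{g(x-1)})\le n/a$ for $g\in\mathcal H_n(2a)$. The conditions $\sigma_g\otimes\mathcal O(H)$ and $\sigma_{g(x-1)}$ have the same charge, so they agree for large $a$ by Lemma 2.1. Replace $a$ by $2a$. ∎

## 7. From distant roots to separated pencils

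An element of $\mathcal U_n(d)$ can have roots arbitrarily close to the real axis, so Theorem C does not yet prove the conjecture. We place each such charge at the centre of a disc whose boundary is already controlled, as in the continuity principle of complex analysis.

The next lemma is half of the Hermite–Biehler theorem. Its proof parallels Chern's determinant comparison for diagonal matrices.

**Lemma 7.1.** *Let $f\in\mathbb C^*\mathcal H_n$. Every member $B$ of its pencil, viewed as a binary form of degree $n$, has $n$ distinct roots in $\mathbb R\cup\{\infty\}$.*

*Proof.* Let $\tau_j$ be the roots of $f$. Put $r=\operatorname{diag}(x-\tau_j)$ and $s=\operatorname{diag}(x-\bar\tau_j)$. The equation $B(x)=0$ forces $|\det r|=|\det s|$. For nonreal $x$ the matrix $r^*r-s^*s$ is definite, so this is impossible.

On $\mathbb R$, the function $\theta=\arg f$ increases strictly, by $n\pi$ in total. The roots of $B$ are the points where $\theta$ takes a given value modulo $\pi$. There are $n$ such points in $\mathbb R\cup\{\infty\}$. ∎

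It follows that $g\in\mathcal H_n$ lies in $\mathcal U_n(d)$ exactly when $\theta(x+d)-\theta(x)<\pi$ for all real $x$, where $\theta=\arg g$. This difference is harmonic on the lower half-plane and tends to $0$ at infinity. By the maximum principle, if $g\in\mathcal U_n(d)$ then
$$g_s(x):=g(x-is)\in\mathcal U_n(d)\qquad\text{for all }s\ge0.$$

**Proposition 7.2.** *Take the family of Theorem C with $\gamma=1$, defined on $\mathcal H_n(a)$. Put $d=30na$. For $g\in\mathcal U_n(d)$, the path $Z_{g_s}$, with $s$ decreasing from $a$ to $0$, lifts to $\operatorname{Stab}(X)$ starting at $\sigma_{g_a}$.*

*Proof.* Put $b=5a$, so that $d=6nb$. For $\kappa\ge0$ define a real operator on polynomials of degree at most $n$:
$$Jf=b\big((1+\kappa x^2)f'-n\kappa xf\big).$$

**Step 1: choice of constants.** Call $f\in\mathbb C^*\mathcal H_n$ *admissible* if distinct roots $t,t'$ of any member of its pencil satisfy
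$$|t-t'|>d\,|1+\kappa tt'|.\tag{7.1}$$
We read this in homogeneous coordinates when a root is $\infty$. It is an open condition on $(f,\kappa)$.

For $\kappa=0$, every $g_s$ is admissible. Also $(1-i\nu J)g_a\in\mathcal H_n(a)$ for $0\le\nu\le1$, by (3.1). By compactness we can fix small $\kappa,\epsilon>0$, with $\kappa d^2\le3$, such that:

- $f_s=(1-i\epsilon J)^{-1}g_s$ is admissible for $0\le s\le a$;
- $(1-i\nu J)f_a\in\mathbb C^*\mathcal H_n(a)$ for $0\le\nu\le1$.

**Step 2: if $B$ is in the pencil of an admissible polynomial, then $B-iJB\in\mathbb C^*\mathcal H_n(a)$.**

The roots $t_j$ of $B$ are simple and $\kappa>0$. So the real forms $B$ and $JB$ have no common zero on $\mathbb R\cup\{\infty\}$. Thus $B-iJB$ has degree $n$ and no real root. At any root $x$,
$$\sum_jw_j=-\frac ib,\qquad w_j=\frac{1+\kappa t_jx}{x-t_j},$$
where $w_j=-\kappa x$ if $t_j=\infty$. One has the identity
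$$\frac{t_j-t_k}{1+\kappa t_jt_k}=\frac{w_j-w_k}{w_jw_k+\kappa}.$$
If $|w_j|,|w_k|\ge3/d$ with $j\ne k$, the right side has modulus at most $(2d/3)/(1-\kappa d^2/9)\le d$. This contradicts (7.1).

So all the $w_j$ but one have modulus less than $3/d$. The remaining one, $w$, belonging to a root $t$, satisfies $|w+i/b|<1/(2b)$. Now $x=(1+wt)/(w-\kappa t)$. By Cauchy–Schwarz,
$$\operatorname{Im}x=\frac{-\operatorname{Im}w\,(1+\kappa t^2)}{|w-\kappa t|^2}\ge\frac{-\operatorname{Im}w}{|w|^2+\kappa}\ge\frac{1/(2b)}{9/(4b^2)+1/(12b^2)}>\frac b5=a.$$
The case $t=\infty$ is the limit of the same formulas.

**Step 3: discs.** For $0\le s\le a$, $\epsilon\le\nu\le1$ and $|\zeta|\le1$, put
$$\Phi(s,\nu,\zeta)=(1-i\nu J)(f_s+\zeta\bar f_s).$$
When $|\zeta|=1$, this equals $\zeta^{1/2}(B-i\nu JB)$ for a member $B$ of the pencil of $f_s$.

We claim that $\Phi(s,1,\zeta)\in\mathbb C^*\mathcal H_n(a)$ for all $|\zeta|\le1$. Write it as $R+\zeta S$, with $R,S$ binary forms of degree $n$. By Step 2, $|R|\ne|S|$ on the connected set $\{\operatorname{Im}x\le a\}\cup\{\infty\}$. At a real point, $\mu=Jf_s/f_s$ has positive imaginary part, so
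$$|R|=|f_s|\,|1-i\mu|>|f_s|\,|1-i\bar\mu|=|S|.$$
Thus $R$ dominates $S$ on the whole set, which proves the claim.

**Step 4: lifting.** By Step 3 and the $\mathbb C$-action, $Z_\Phi$ lifts continuously over the simply connected set $\{\nu=1\}$.

For $|\zeta|=1$, changing $\nu$ composes the charge with an orientation-preserving real-linear map of $\mathbb C$. So the action of $\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$ extends the lift over $\{|\zeta|=1\}$. On this compact family, $K\le K_0$ for some $K_0$.

Suppose the lift has been extended to all $(s,\zeta)$ and $\nu_0\le\nu\le1$. It agrees with the boundary lift by (F2). Corollary 3.5 gives $K\le2K_0$ throughout. By Corollary 3.3 and (F2), the lift extends further in $\nu$, by a step independent of $\nu_0$, $s$ and $\zeta$. It therefore reaches $\nu=\epsilon$.

Since $\Phi(s,\epsilon,0)=g_s$, we have lifted the required path. The path $\nu\mapsto\Phi(a,\nu,0)$ stays in $\mathbb C^*\mathcal H_n(a)$, so the lift at $s=a$ is an even shift of $\sigma_{g_a}$. Undo that shift. ∎

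For $g\in\mathcal U_n(30na)$, take the endpoint of this lift. By (F2), the resulting family is continuous and equivariant under $\otimes\,\mathcal O(H)$. **This proves Theorem A for arbitrary $(X,H)$.**

## 8. Abelian varieties

We need a uniqueness statement of the kind introduced in [Li1].

**Lemma 8.1.** *Let $L$ be very ample on a smooth projective equidimensional $Y$. Let $\sigma,\sigma'$ have the same charge, and suppose both satisfy*
$$\phi^\pm(E)-1\le\phi^\pm(E\otimes L^{-1})\le\phi^\pm(E)\qquad\text{for all }E\neq0.$$
*Then skyscraper sheaves are semistable for both. If each has the same phase for $\sigma$ and $\sigma'$, then $\sigma=\sigma'$.*

*Proof.* We use induction on $\dim Y$. Dimension $0$ is clear.

By (F5), both conditions restrict to every smooth $D\in|L|$, and the restrictions inherit the hypotheses. Every point lies on such a $D$, which proves the first claim. Under the assumption on phases, the two restrictions to $D$ agree.

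Let $E\in\mathcal P(\phi)$ and $F\in\mathcal P'(<\phi-1)$, and put $M_j=\operatorname{Hom}(E,F\otimes L^{-j})$. The derived restriction $E|_D$ has phases $\ge\phi$. For $j\ge0$, the restriction $(F\otimes L^{-j})|_D$ has phases $<\phi$. So the equation of any smooth $D$ induces an isomorphism $M_{j+1}\to M_j$.

Fix one such equation $s_0$. The operators $s_0^{-1}s=ss_0^{-1}$ on $M_1$, for $s\in H^0(L)$, commute. If $M_1\ne0$, they have a common eigenvector. That vector is killed by a hyperplane of sections. This hyperplane is either base-point free or consists of all sections vanishing at one point. By Bertini it contains the equation of a smooth divisor, a contradiction.

Thus $\operatorname{Hom}(E,F)=0$, and so $\phi^-_{\sigma'}\ge\phi^-_\sigma-1$. By symmetry and Lemma 2.1, $\sigma=\sigma'$. ∎

*Proof of Theorem A for abelian $X$.* Translations and $\operatorname{Pic}^0(X)$ act trivially on numerical stability conditions [Pol, Theorem 3.5.1]. For multiplication by $m$, the object $[m]^*[m]_*G$ is a sum of translates of $G$. So (F4) applies to $[m]$.

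Take the family of Theorem C with $\gamma=1$. For $g\in\mathcal H_n(a/m^2)$ put
$$g^{[m]}(x)=m^{2n}g(x/m^2),\qquad\sigma_g^m=(-2n\log m)\cdot[m]_\sharp\sigma_{g^{[m]}}.$$
Since $[m]^*$ multiplies $\mathrm{ch}_j$ by $m^{2j}$, this continuous family has charge $Z_g$ and full support. Since $[m]^*\mathcal O(H)\equiv\mathcal O(m^2H)$ modulo $\operatorname{Pic}^0$, it is equivariant under $\otimes\,\mathcal O(H)$.

Let $L=\mathcal O(kH)$ be very ample, and fix $g_0\in\mathcal H_n(a+nk)$. By Corollary 3.6, every $\sigma^m_{g_0}$ satisfies the inequalities of Lemma 8.1. By translation invariance, its skyscraper sheaves have a common phase. Their charge is $n!$, so this phase is an even integer. Shift each family so that it is $0$.

Lemma 8.1 now shows that all the families agree at $g_0$. By (F2) they agree wherever two of them are defined. They glue to a family on $\bigcup_m\mathcal H_n(a/m^2)=\mathcal H_n$. ∎

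*Proof of Theorem B.* The map $(\lambda,g)\mapsto\lambda\cdot\sigma_g$ is continuous and injective. It is open, because $(\lambda,g)\mapsto e^\lambda Z_g$ is a local homeomorphism to $\operatorname{Hom}(\Lambda_H,\mathbb C)$. We show that its image is closed.

Suppose $\lambda_j\cdot\sigma_{g_j}\to\sigma$, and write the charge of $\sigma$ as $Z_f$. For each $t\in\mathbb Q$ there is a simple semihomogeneous bundle with Chern character proportional to $e^{tH}$ [Muk]. Such bundles are stable for every numerical stability condition [FLZ, Corollary 2.16]. The support property gives $|f(t)|\ge c\|\mathbf v(t)\|$ for some $c>0$ and all rational $t$, hence for all real $t$.

So $f$ has degree $n$ and no real root. As $e^{\lambda_j}g_j\to f$, the $g_j$ converge to some $g\in\mathcal H_n$. Then $\lambda_j\cdot\sigma_g\to\sigma$, which forces $(\lambda_j)$ to be Cauchy. Thus $\sigma$ is in the image.

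Finally, $\mathcal H_n=\operatorname{Sym}^n\mathfrak h$ is contractible. For very general $(X,H)$, the rational numerical ring is generated by $H$ [Mat], so $\operatorname{Stab}_H(X)=\operatorname{Stab}(X)$. ∎
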